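\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{prelem}{Theorem}
\renewcommand{\theprelem}{\Alph{prelem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remarka}[theorem]{Remark}
\newenvironment{remark}{\begin{remarka}\rm}{\end{remarka}}
\newenvironment{proof}{\par\noindent{\bf Proof.}}{\hfill\rule{2mm}{2mm}\par\medskip}
\newcommand{\step}[1]{\par\medskip\noindent{\bf Step #1:}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Av}{\mathrm{Av}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}

\title{Graph norms and sparse graph limits}
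\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
Hatami proved that the homomorphism density of a finite bipartite graph defines a norm exactly when it satisfies a H\"older type inequality. We extend this theorem to sequences of bounded degree graphs, allowing an error $e^{o(|E|)}$, and determine the structure that the inequality forces. A locally convergent sequence satisfies it for all matrices close to the all-ones matrix if and only if its limit is a single graph, finite or infinite, in which any two vertices at distance two are separated by a reflection. No amenability is assumed, and the possible limits include trees and hyperbolic tilings.

We deduce a stability theorem for graph norms whose constants do not depend on the size of the graph. We also prove that the partition function per edge of a bipartite lattice is a norm of the interaction matrix, at all temperatures, if and only if the lattice has the same separation property.
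\end{abstract}

\section{Introduction}

Let $G=(X,Y;E)$ be a finite bipartite graph and let $w$ be a positive matrix whose rows and columns are indexed by a finite probability space. Choose an independent random index $x_v$ for every vertex $v$, and put
$$t_G(w):=\E\prod_{(u,v)\in E}w(x_u,x_v),\qquad \|w\|_G:=t_G(w)^{1/|E|}.$$
If $\chi$ assigns a matrix $\chi(e)$ to each edge $e$, define $t_G(\chi)$ in the same way. In graph theory $t_G(w)$ is a homomorphism density, and in statistical mechanics $\|w\|_G$ is the partition function per edge. Lov\'asz asked which graphs give rise to norms in this way. A graph for which $\|\cdot\|_G$ satisfies the triangle inequality on positive matrices is now called {\sf weakly norming}. The study of these graphs rests on the following theorem of Hatami~\cite{Hat}.

\begin{prelem}\label{thm:A}
A graph $G$ is weakly norming if and only if $t_G(\chi)\le\prod_{e\in E}\|\chi(e)\|_G$ for every $\chi$.
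\end{prelem}

Hatami used it to show that hypercubes are weakly norming. Conlon and Lee~\cite{CL} obtained examples from all finite reflection groups, and conjectured that a graph is weakly norming exactly when its cut involutions generate an edge-transitive group. Sidorenko~\cite{Sid} proved that weakly norming graphs are edge-transitive, and Garbe, Hladk\'y and Lee~\cite{GHL} that their components are isomorphic. Further analytic characterizations appear in~\cite{DGHRR,LS}. Kr\'al', Martins, Pach and Wrochna~\cite{KMPW} showed that edge-transitivity is not enough: the torus $C_{2n}\square C_{2n}$ is not weakly norming for $n\ge3$.

These results concern an exact inequality for one finite graph. They do not describe large graphs that nearly satisfy the triangle inequality, or the infinite graphs on which partition functions are usually studied. Here the answer is different. For example, we shall see that the functions $\|\cdot\|_{C_{2n}\square C_{2n}}$ converge to a norm.

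In this article we answer Lov\'asz's question for lattices, and prove a structure theorem for all sequences of bounded degree. The analytic equivalence in Theorem~\ref{thm:A} carries over easily (Theorem~\ref{thm:tensor}). Our main result, Theorem~\ref{thm:main}, says that the H\"older inequality near the all-ones matrix is equivalent to a combinatorial property of the local limit. Theorem~\ref{thm:lattice} says that for finite graphs and lattices this property gives a norm on all matrices. For other limits we obtain the inequality only near the all-ones matrix; see Section~\ref{sec:open}.

Several ideas in the proofs come from earlier work. Folding a graph by the Cauchy--Schwarz inequality is the method of~\cite{CL} and of the chessboard estimates~\cite{FILS,Bis}, and for $\Z^d$ the positive half of Theorem~\ref{thm:lattice} is a variant of those estimates. Extracting positive semidefinite matrices from second order perturbations is due to~\cite{KMPW}; see also~\cite{LS}. Borgs, Chayes, Kahn and Lov\'asz~\cite{BCKL} showed that partition functions near the all-ones matrix determine the local limit. A separation condition like ours occurs for finite tensor networks in~\cite{GJK,GJ}. We add two main ingredients. One is an exploration that builds a reflection vertex by vertex from a positive semidefinite kernel. The other is a random folding process, in which relative entropy replaces the Cauchy--Schwarz inequality.

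\section{Definitions and main results}

\subsection{Notations and definitions}

Fix an integer $\Delta$. All graphs are simple and bipartite, with all degrees between $1$ and $\Delta$. Homomorphisms and isomorphisms respect the bipartition. The graphs $G$ and $G_n=(X_n,Y_n;E_n)$ are finite, while $H$ is connected and may be infinite. We write $N(v)$ for the set of neighbors of $v$, and identify a set of edges with the subgraph that it spans.

A {\sf matrix} is a function $w:\Omega\times\Omega\to(0,\infty)$, where $(\Omega,\mu)$ is a finite probability space. The elements of $\Omega$ are {\sf states}, and those of mass zero are {\sf null}. We call $w$ {\sf $\epsilon$-flat} if $|w-1|<\epsilon$ everywhere. A {\sf palette} is a finite set of matrices on one space, and a {\sf coloring} is a map from the edges of a graph to a palette.

The connected graphs with a root edge form a compact space, in which two graphs are close if they have isomorphic balls of large radius around their roots. A sequence $(G_n)$ is {\sf locally convergent}~\cite{BS} if the component of a uniformly random edge, rooted at that edge, converges in distribution. Every sequence has a locally convergent subsequence, and the same holds for colored graphs with a fixed palette. We write $G_n\to H$ if $H$ is edge-transitive and the limit is concentrated on $H$.

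\subsection{Norming and H\"older sequences}

\begin{definition}
A sequence $(G_n)$ is called
\begin{itemize}
\item {\bf norming:} if $\|u+w\|_{G_n}\le\|u\|_{G_n}+\|w\|_{G_n}+o(1)$ for any two matrices $u,w$ on the same space;
\item {\bf H\"older:} if for every palette and all colorings $\chi_n$ of $G_n$ from it,
\begin{equation}\label{eq:holder}
\log t_{G_n}(\chi_n)\le\sum_{e\in E_n}\log\|\chi_n(e)\|_{G_n}+o(|E_n|);
\end{equation}
\item {\bf H\"older near $1$:} if there is an $\epsilon>0$ such that (\ref{eq:holder}) holds for every palette of $\epsilon$-flat matrices.
\end{itemize}
\end{definition}

For a constant sequence the error terms disappear, so the next statement contains Theorem~\ref{thm:A}.

\begin{theorem}\label{thm:tensor}
A sequence is norming if and only if it is H\"older.
\end{theorem}

\subsection{Reflective graphs}

\begin{definition}
A {\sf reflection} of $H$ is an automorphism $\sigma$ of order two whose moved vertices induce a subgraph with exactly two components $L$ and $R$, where $\sigma L=R$. It {\sf separates} every vertex of $L$ from every vertex of $R$. The graph $H$ is {\sf reflective} if any two vertices at distance two are separated by a reflection.
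\end{definition}

Thus a reflection is a cut involution in the sense of~\cite{CL} with connected sides. Reflective graphs are edge-transitive by Lemma~\ref{lem:walls} below.

\begin{theorem}\label{thm:main}
A locally convergent sequence $(G_n)$ is H\"older near $1$ if and only if $G_n\to H$ for a reflective graph $H$. In that case $\epsilon$ can be chosen to depend only on $\Delta$.
\end{theorem}

In particular the limit of a locally convergent norming sequence is a single reflective graph. This gives a stability theorem.

\begin{corollary}\label{cor:stability}
For all $\Delta$, $r$ and $\eta>0$ there are $q$ and $\delta>0$ with the following property. Suppose that
$$\|u+w\|_G\le(1+\delta)(\|u\|_G+\|w\|_G)$$
for all positive $q\times q$ matrices with the uniform measure. Then there is a reflective graph $H$ such that all but $\eta|E(G)|$ edges of $G$ have the same ball of radius $r$ as an edge of $H$.
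\end{corollary}
\begin{proof}
Otherwise take a counterexample $G_n$ for $q=n!$ and $\delta=1/n$. The asymptotic triangle inequality then holds on every space with rational masses. Changing each mass by a factor of at most $\lambda$ changes $\|w\|_{G_n}$ by a factor of at most $\lambda^2$, so $(G_n)$ is norming. Theorems~\ref{thm:tensor} and~\ref{thm:main}, applied to a locally convergent subsequence, give a contradiction.
\end{proof}

\begin{remark}
The degree bound cannot be dropped. If the average degree of $G_n$ tends to infinity, then $\|w\|_{G_n}$ tends to the $L_\infty$ norm of $w$, whatever the structure of $G_n$.
\end{remark}

\subsection{Lattices}

A {\sf lattice} is a connected graph $H$ on which some $\Z^d$, $d\ge0$, acts freely by automorphisms with finitely many orbits. The case $d=0$ is that of finite graphs. Fix representatives of the orbits of edges, and let the {\sf box} $B_n$ consist of their translates by $\{-n,\dots,n\}^d$. The limit $\|w\|_H:=\lim\|w\|_{B_n}$ exists by Lemma~\ref{lem:local}.

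\begin{theorem}\label{thm:lattice}
For a lattice $H$ the following are equivalent.
\begin{itemize}
\item[{\bf (i):}] $\|\cdot\|_H$ satisfies the triangle inequality for all positive matrices.
\item[{\bf (ii):}] The sequence of boxes is H\"older near $1$.
\item[{\bf (iii):}] $H$ is reflective.
\end{itemize}
If they hold, then every sequence $G_n\to H$ is norming, and $\|w\|_{G_n}\to\|w\|_H$.
\end{theorem}

Under these conditions $w\mapsto\lim_{\eta\downarrow0}\|\,|w|+\eta\,\|_H$ is a norm on the real matrices over any space without null states. For $d=0$ the theorem shows that the inequality in Theorem~\ref{thm:A} need only be checked in an arbitrarily small neighborhood of the all-ones matrix.

\subsection{Examples}

The grid $\Z^d$ is reflective: use the hyperplanes $x_i=c$ and $x_i\pm x_j=c$ with $c\in\Z$. Hence the even tori form a norming sequence. Biregular trees are reflective, since any two branches at a vertex can be exchanged. More generally, the construction of~\cite{CL} works for infinite Coxeter groups. Let $(W,S)$ be a Coxeter system with $S=I\cup J$, where $I$ and $J$ generate finite subgroups $W_I$ and $W_J$. Let $H(W,I,J)$ have parts $W/W_I$ and $W/W_J$ and edges $(xW_I,xW_J)$ for $x\in W$.

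\begin{proposition}\label{prop:coxeter}
The graph $H(W,I,J)$ is reflective and is a local limit of finite graphs.
\end{proposition}
\begin{proof}
Each $s\in S$ exchanges the two halves $\{x:\ell(sx)>\ell(x)\}$ and $\{x:\ell(sx)<\ell(x)\}$ of $W$. Every edge of the Cayley graph between the halves has the form $\{x,sx\}$. So a coset either lies in one half or is fixed by $s$, and cosets in opposite halves are not adjacent. Consequently each component of the set of moved vertices defines a reflection, which acts as $s$ on that component and its image.

Call two distinct neighbors of the vertex $W_I$ a bad pair if no reflection separates them. For $s\in I$, consider the map that applies $s$ to the cosets in the second half and fixes the others. On a bad pair it agrees with an automorphism, so it takes bad pairs to bad pairs. But it replaces $xW_J$ by $x'W_J$, where $x'$ is the shorter of $x$ and $sx$. A suitable composition of such maps therefore sends all neighbors of $W_I$ to $W_J$, and there are no bad pairs. The same argument applies at $W_J$.

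Finally, $W$ is residually finite and has finite vertex stabilizers, so suitable finite quotients converge to $H(W,I,J)$.
\end{proof}

The triangle groups give the hexagonal lattice and every regular hyperbolic tiling whose faces have even length.

\begin{remark}
For infinite graphs, edge-transitivity under the group generated by reflections does not imply reflectivity. Glue copies of $C_6\square C_6$ in a tree-like way, so that every vertex lies in two copies. The two branches at a vertex can be exchanged so as to match any prescribed edges at that vertex, one from each branch. So the reflections generate an edge-transitive group. A reflection separating $(1,0)$ from $(0,1)$ in one copy would fix $(0,0)$ and $(1,1)$, and would act on that copy by exchanging the coordinates. This is impossible, as the diagonal does not disconnect the torus.
\end{remark}

\section{Proofs}

\subsection{Proof of Theorem~\ref{thm:tensor}}

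We adapt the tensor power argument of~\cite{Hat}. If the sequence is H\"older, expand $t_{G_n}(u+w)$ as a sum over the colorings from $\{u,w\}$. The error in (\ref{eq:holder}) is uniform over these colorings, so
$$t_{G_n}(u+w)\le e^{o(|E_n|)}(\|u\|_{G_n}+\|w\|_{G_n})^{|E_n|}.$$

Conversely, suppose that (\ref{eq:holder}) fails for a palette $w_1,\dots,w_m$. After passing to a subsequence and rescaling the matrices, we have $\|w_i\|_{G_n}\to1$ for each $i$, and $t_{G_n}(\chi_n)\ge c^{|E_n|}$ for some $c>1$. One term in the expansion of $t_{G_n}(\sum_iw_i^{\otimes k})$ is $t_{G_n}(\chi_n)^k$. Thus $\|\sum_iw_i^{\otimes k}\|_{G_n}\ge c^k$, while $\sum_i\|w_i^{\otimes k}\|_{G_n}\to m$. Taking $c^k>m$ shows that the sequence is not norming.

\subsection{Tools for Theorem~\ref{thm:main}}

For a finite set $A$ of colored edges, let
$$\psi(A,\chi):=\sum_{B\subseteq A}(-1)^{|A\setminus B|}\log t_B(\chi).$$
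Then $\log t_G(\chi)=\sum_{A\subseteq E}\psi(A,\chi)$, and $\psi(A,\chi)=0$ unless $A$ is connected. From now on, sums over $A$ run over nonempty finite connected sets of edges. At most $(6\Delta)^k$ such sets of size $k$ contain a given edge.

To {\sf pin} a set $U$ of vertices is to prescribe the states $x_u$ for $u\in U$ instead of choosing them at random. Null states are allowed. We write $\psi^U$ for the resulting version of $\psi$. The following is a standard high temperature estimate; compare~\cite{BCKL}.

\begin{lemma}\label{lem:expansion}
There is an $\epsilon_1=\epsilon_1(\Delta)>0$ such that $|\psi^U(A,\chi)|\le(12\Delta)^{-|A|}$ for all $\epsilon_1$-flat palettes and all pinnings.
\end{lemma}
\begin{proof}
Let $\epsilon_0=(24\Delta4^\Delta)^{-1}$, and allow complex entries with $|\chi(e)-1|\le\epsilon_0$. We show by induction on $|B|$ that $|t_B/t_{B-e}-1|\le1/2$ for $e\in B$. Expand $\prod_f(1+(\chi(f)-1))$ and sort the terms by the component $C$ containing $e$. This gives
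$$t_B=t_{B-e}+\sum_{C\ni e}t_{B_C}\,\E\prod_{f\in C}(\chi(f)-1),$$
where $B_C$ consists of the edges of $B$ that miss $V(C)$. By induction $|t_{B_C}|\le4^{\Delta|C|}|t_{B-e}|$. So the sum has modulus at most $|t_{B-e}|\sum_{k\ge1}4^{-k}$, as required.

Hence $\log t_B$ is analytic with $|\log t_B|\le|B|$, and $|\psi^U(A)|\le4^{|A|}$. Also $\psi^U(A)$ vanishes whenever one of the matrices on $A$ equals $1$. If we replace $\chi$ by $1+z(\chi-1)$, it therefore has a zero of order at least $|A|$ at $z=0$. The Schwarz lemma gives the claim with $\epsilon_1=\epsilon_0/(48\Delta)$.
\end{proof}

Until Section~\ref{sec:latticeproof} all matrices are $\epsilon$-flat for some $\epsilon\le\epsilon_1$. The sets of size $k$ through a given edge then contribute at most $2^{-k}$ to $\sum_A|\psi^U(A)|$. This justifies the rearrangements of sums and the limits below.

For a tuple $\bp$ of distinct vertices, pinned to a tuple $\by$ of states, put
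$$Z(\bp;\by):=\exp\sum_A\bigl(\psi^{\bp}(A,\chi)-\psi(A,\chi)\bigr).$$
In a finite graph this is the ratio of the pinned density to the unpinned one. In an infinite graph it is the limit of these ratios along any exhaustion. It is a continuous function of the rooted graph. It is also continuous in the entries and the masses, uniformly over all graphs. The numbers $Z(\bp;\by)\prod_i\mu(y_i)$ are the marginals of the {\sf Gibbs measure}, whose expectation we denote by $\langle\cdot\rangle_\chi$.

Suppose that every edge carries the same symmetric matrix $w$, and that $y_i$ is null and occurs only once in $\by$. The unpinned density does not involve the row of $y_i$, so $Z$ is a polynomial of degree at most $\Delta$ in that row. For a state $z$ not in $\by$, let
$$D_z:=w(y_i,z)\,\frac{\partial}{\partial w(y_i,z)}.$$
This operator multiplies each term of the pinned density by the number of unpinned neighbors of $p_i$ in state $z$. Therefore
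\begin{equation}\label{eq:pin}
D_zZ(\bp;\by)=\mu(z)\sum_{p\in N(p_i)\setminus\bp}Z(\bp p;\by z).
\end{equation}
These statements pass from finite to infinite graphs because the polynomials have bounded degree.

We turn to reflections. Let $\Gamma$ be the automorphism group of $H$, with the topology of pointwise convergence. A {\sf wall} is the ordered pair $M=(L,R)$ of sides of some reflection $\sigma$. Its {\sf boundary} $\partial M$ is the set of fixed vertices with a neighbor in $L$, or equivalently in $R$. The {\sf fold} $\pi$ agrees with $\sigma$ on $R$ and is the identity elsewhere, and the opposite fold is $\pi'=\sigma\pi$. Both are homomorphisms from $H$ to $H$. Let $K_L$ be the compact group of automorphisms that fix every vertex outside $L$. Finally, let $g(a,b)$ be the sum of $(2\Delta)^{-\text{length}}$ over all walks from $a$ to $b$.

\begin{lemma}\label{lem:walls}
Let $\sigma$ be a reflection with wall $(L,R)$.
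\begin{itemize}
\item[{\bf (i):}] If $a\in L$ and $b\in R$, then $g(a,\sigma b)>g(a,b)$.
\item[{\bf (ii):}] Every vertex lies on the boundary of at most $3^\Delta$ walls.
\item[{\bf (iii):}] The reflections with wall $(L,R)$ are the maps $\gamma\sigma\gamma^{-1}$ with $\gamma\in K_L$.
\item[{\bf (iv):}] If $H$ is reflective, then the stabilizer $\Gamma_v$ is transitive on $N(v)$ for every $v$. The group $\Gamma$ is edge-transitive, and is generated by the stabilizers of the two ends of any edge.
\end{itemize}
\end{lemma}
\begin{proof}
{\bf (i):} Reflect a walk from $a$ to $b$ after its first fixed vertex. This is a bijection onto the walks from $a$ to $\sigma b$ that leave $L$. Since $L$ is connected, some walk does not leave it.

{\bf (ii):} Let $v\in\partial M$. By (i), the function $\sum_{a\in L\cap N(v)}g(a,\cdot)-\sum_{b\in R\cap N(v)}g(b,\cdot)$ is positive on $L$, negative on $R$ and zero elsewhere. So $M$ is determined by its trace on $N(v)$.

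{\bf (iii):} These maps are reflections with the given wall. If $\sigma'$ is any such reflection, let $\gamma$ agree with $\sigma'\sigma$ on $L$ and with the identity elsewhere. Then $\gamma\in K_L$ and $\sigma'=\gamma\sigma\gamma^{-1}$.

{\bf (iv):} A reflection separating $a,b\in N(v)$ fixes $v$, and replacing $b$ by its image increases $g(a,b)$. After finitely many such steps $b=a$. For an edge $uv$, the orbit of $uv$ under $\langle\Gamma_u,\Gamma_v\rangle$ is thus closed under passing to adjacent edges. This subgroup is therefore edge-transitive. It contains the stabilizer of $uv$, so it equals $\Gamma$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}: necessity}

Assume (\ref{eq:holder}) for $\epsilon$-flat palettes, where $\epsilon\le\epsilon_1$. By a {\sf model} we mean a finite probability space with a symmetric $\epsilon$-flat matrix $w$.

\step{1} We show that the limit distribution $\nu$ is concentrated on one edge-transitive graph.

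Fix a model and a function $f:\Omega^2\to\mathbb{R}$. For small $s>0$ let $w_s=we^{sf}$, and for $e=(u,v)\in E_n$ let $m_e(s)=\langle f(x_u,x_v)\rangle_{w_s}$. Let $T$ be the set of edges on which $m_e(0)$ exceeds its average over $E_n$. Let $\chi_n$ be $w_s$ on $T$ and $w$ elsewhere. Jensen's inequality gives
$$\log\frac{t_{G_n}(\chi_n)}{t_{G_n}(w)}\ge s\sum_{e\in T}m_e(0),\qquad \log\frac{t_{G_n}(w_s)}{t_{G_n}(w)}\le s\sum_{e\in E_n}m_e(s).$$
By (\ref{eq:holder}),
$$\sum_{e\in T}m_e(0)\le\frac{|T|}{|E_n|}\sum_{e\in E_n}m_e(s)+o(|E_n|).$$
Let $n\to\infty$ and then $s\to0$. It follows that $m_e(0)$, evaluated at the root edge, is constant on the support of $\nu$. Thus $Z(u,v;y_1,y_2)$ at the root edge $(u,v)$ is constant on the support. This holds first for states of positive mass, and then for all states by continuity.

Consider a tree on $\{1,\dots,k\}$ in which every $i>1$ is joined to an earlier vertex. Let $y_1,\dots,y_k$ be distinct null states. Form the sum $\sum_{\bp}Z(\bp;\by)$ over the injective edge-preserving maps $\bp$ of the tree for which $(p_1,p_2)$ is the root edge. We claim that in every model this sum is constant on the support of $\nu$. We know this for $k=2$. To attach a leaf at $i$, give the new state $z$ mass $\eta$, apply (\ref{eq:pin}), divide by $\eta$ and let $\eta\to0$.

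Now take a model with one state of mass $1$, whose row is identically $1$. The sum becomes the polynomial
$$\sum_{\bp}\ \prod_{i<j:\ p_i\sim p_j}w(y_i,y_j).$$
Comparing monomials shows that all graphs in the support have the same finite connected rooted induced subgraphs. Their balls embed in each other, and so the rooted graphs are isomorphic. The support of a local limit is closed under moving the root. Hence $G_n\to H$ for an edge-transitive $H$.

\step{2} Fix a vertex $v$ of $H$ and a nonconstant map $c:N(v)\to\{1,\dots,\Delta\}$. We show that for every model and every state $x$, the kernel
\begin{equation}\label{eq:kernel}
(y,y')\mapsto\sum_{a,b\in N(v):\ c(a)\ne c(b)}Z(v,a,b;x,y,y')
\end{equation}
is positive semidefinite.

Assume $v\in X$; the other case is symmetric. Given $f:\Omega^2\to\mathbb{R}$ and a small $s$, define matrices on $\Omega\times\{-1,1\}^\Delta$, with uniform signs, by
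$$w_j\bigl((x,\xi),(y,\xi')\bigr)=w(x,y)\bigl(1+s\,\xi_jf(x,y)\bigr).$$
They differ by a relabeling of states, so $\|w_j\|_{G_n}$ does not depend on $j$. Call $u\in X_n$ good if its ball of radius $r$ is isomorphic to that of $v$. At each good $u$, transfer $c$ by such an isomorphism and give the edge $ua$ the matrix $w_{c(a)}$. Give all other edges $w_1$, and call this coloring $\chi_n$.

Write $f_a=f(x_u,x_a)$. Averaging over the signs at $u$ produces the factor
$$1+s^2\sum_{\{a,b\}:\ a\ne b,\ c(a)=c(b)}f_af_b+O(s^4).$$
So, with $Q_u=\sum_{(a,b):\,c(a)\ne c(b)}f_af_b$,
$$\frac{t_{G_n}(\chi_n)}{t_{G_n}(w_1)}=\Bigl\langle\prod_{u\text{ good}}\bigl(1-\tfrac12s^2Q_u+O(s^4)\bigr)\Bigr\rangle_{w_1}.$$
The left side is at most $e^{o(|E_n|)}$ by (\ref{eq:holder}), and there are $(1+o(1))|E_n|/\deg v$ good vertices. Apply Jensen's inequality, and let $n\to\infty$, $r\to\infty$ and $s\to0$ in this order. We obtain $\langle Q_v\rangle_w\ge0$ in $H$. Taking $f$ supported on the row of $x$ proves the assertion when all masses are positive. The general case follows by continuity.

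\step{3} We show that this positivity propagates. A {\sf frame} is a list $(\bs,\bp,\bq)$ of distinct vertices of $H$, divided into three tuples, where $\bp$ and $\bq$ have the same length $k$. Let $\C$ be a finite set of frames with tuples of common lengths. Call $\C$ {\sf positive} if it is nonempty and
$$K(\by,\by'):=\sum_{(\bs,\bp,\bq)\in\C}Z(\bs\bp\bq;\bx\by\by')$$
is a positive semidefinite kernel on $\Omega^k$, for every model and every $\bx$. By Step~2 the set $\C_0=\{(v,a,b):a,b\in N(v),\ c(a)\ne c(b)\}$ is positive.

The {\sf pattern} of $\bp$ records the pairs of indices for which $p_i\sim p_j$ and those for which $p_i\sim s_j$. The pattern of $\bq$ is defined likewise. For a fixed index $i$ we extend frames in two ways, always by vertices outside the frame.
\begin{itemize}
\item $\C'$ consists of all extensions of frames in $\C$ obtained by appending a common neighbor of $p_i$ and $q_i$ to $\bs$.
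\item $\C''$ consists of all extensions obtained by appending a neighbor of $p_i$ to $\bp$ and a different vertex, adjacent to $q_i$, to $\bq$.
\end{itemize}

\begin{claim}\label{claim:grow}
Let $\C$ be positive.
\begin{itemize}
\item[{\bf (i):}] No frame in $\C$ has an edge between $\bp$ and $\bq$.
\item[{\bf (ii):}] If $P$ is the pattern of $\bp$ in some frame of $\C$, then the frames in which both $\bp$ and $\bq$ have pattern $P$ form a positive set.
\item[{\bf (iii):}] If $\C'$ is nonempty, then it is positive.
\item[{\bf (iv):}] If $\C'$ is empty, and in some frame $p_i$ or $q_i$ has a neighbor outside the frame, then $\C''$ is positive.
\end{itemize}
\end{claim}
\begin{proof}
{\bf (i):} Take one state $x$ of mass $1$ and two null states $y,y'$. Let $w(y,y')=\theta>1$, and let all other entries be $1$. For the constant tuples $\bx,\by,\by'$ we have $K(\by,\by)=K(\by',\by')=|\C|$. A frame with $m$ edges between $\bp$ and $\bq$ contributes $\theta^m$ to $K(\by,\by')$. So $m=0$ for every frame.

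Replacing a pinned state by a null copy of it does not change $Z$. We may thus assume that $\bx$ consists of distinct null states of $\Omega$, and that $\by$ and $\by'$ consist of new null states adjoined to $\Omega$. Let $\lambda$ be the list of entries $w(y_i,y_j)$ and $w(y_i,z)$, $z\in\Omega$, and define $\lambda'$ similarly. By (i), $K$ is a polynomial in $\lambda$ and $\lambda'$ alone. Any finite set of values of $\lambda$ can be realized in one model. Hence positivity means that $K(\lambda,\lambda')$ is a positive semidefinite kernel on an open box. Equivalently, its coefficient matrix is positive semidefinite.

{\bf (ii):} In the term of a frame, the variables $w(y_i,y_j)$ and $w(y_i,x_j)$ occur only through the monomial that records the pattern of $\bp$. So the frames with both patterns equal to $P$ give a principal submatrix of the coefficient matrix. If there were no such frames, this submatrix would vanish, and so would the rows through it. But $P$ occurs and $Z>0$, so those rows are not all zero.

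{\bf (iii), (iv):} Let $z,z'$ be states of $\Omega$ outside $\bx$, and let $D'_{z'}$ be the analogue of $D_z$ for $y'_i$. As in (\ref{eq:pin}), counting pairs of neighbors gives
\begin{equation}\label{eq:two}
D_zD'_{z'}K=1_{z=z'}\,\mu(z)\,K'(\by,\by')+\mu(z)\mu(z')\,K''(\by z,\by'z').
\end{equation}
Here $K'$ is the kernel of $\C'$ at $\bx z$, and $K''$ is the kernel of $\C''$ at $\bx$. The left side is a positive semidefinite kernel in the pairs $(\lambda,z)$ and $(\lambda',z')$, because it applies the same family of linear functionals to both arguments of $K$.

For (iii), take $z=z'$, divide by $\mu(z)$ and let $\mu(z)\to0$. For (iv) we have $K'=0$. So $K''$ is positive semidefinite when the last coordinates have positive mass, and by continuity always. If $p_i$ has an outside neighbor in some frame and $\mu(z)>0$, then $D_zK>0$. At $\lambda=\lambda'$ the Cauchy--Schwarz inequality gives $(D_zK)^2\le K\cdot D_zD'_zK$, so $\C''$ is nonempty. The argument for $q_i$ is the same.
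\end{proof}

\step{4} We prove the following.

\begin{claim}\label{claim:wall}
For every nonconstant $c:N(v)\to\{1,\dots,\Delta\}$ there is a wall $M$ with $v\in\partial M$ such that no reflection with wall $M$ preserves $c$.
\end{claim}
\begin{proof}
Start from $\C_0$, and treat the indices $i=1,2,\dots$ in turn, including those created along the way. As long as $p_i$ or $q_i$ has an outside neighbor in some frame, pass to $\C'$ if it is nonempty and to $\C''$ otherwise, and then restrict to one pattern. Each such round adds a neighbor of $p_i$ to every frame, so an index needs at most $\Delta$ rounds. By Claim~\ref{claim:grow} we obtain a finite or infinite sequence of positive sets $\C_0,\C_1,\dots$.

By K\"onig's lemma we can choose one frame from each set so that each extends the previous one. Let the first be $(v,a,b)$. Let $L$ be the set of all the $p_i$, and $R$ the set of all the $q_i$. Both sets are connected, and no edge joins them. All their other neighbors are among the $s_j$, and their patterns agree. Hence exchanging $p_i$ with $q_i$ for all $i$, and fixing every other vertex, defines a reflection $\sigma$ with wall $M=(L,R)$ and $\sigma b=a$.

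Suppose that a reflection $\gamma\sigma\gamma^{-1}$ with $\gamma\in K_L$ preserves $c$. It sends $b$ to $\gamma a$, so $c(\gamma a)=c(b)\ne c(a)$ and $(v,a,\gamma a)\in\C_0$. We show by induction that if $(\bs,\bp,\bq)$ is the chosen frame of $\C_m$, then $(\bs,\bp,\gamma\bp)\in\C_m$ too.

If the next round appends $s$ to $\bs$, then $s$ lies outside $L$ and is adjacent to both $p_i$ and $\gamma p_i$. So it can be appended to the second frame as well. Suppose instead that the round appends $p$ to $\bp$. By Claim~\ref{claim:grow}(i) for the second frame, $p\notin\gamma\bp$ and $\gamma p\notin\bp$. Also $p\ne\gamma p$, since $\C_m'$ is empty. So $p$ and $\gamma p$ can be appended. In both cases the extended frame survives the restriction to a pattern, because $\gamma$ fixes $\bs$.

It follows that $\bp$ and $\gamma\bp$ are disjoint at every stage. This contradicts $\gamma L=L$.
\end{proof}

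\step{5} Let $\mathcal K$ be the set of maps $c:N(v)\to\{1,\dots,\Delta\}$ that take different values on any two distinct neighbors not separated by a reflection. It contains the injective maps. To prove that $H$ is reflective, it suffices to find a constant map in $\mathcal K$.

Let $\sigma$ be a reflection fixing $v$. On an unseparated pair, each of its folds agrees with the identity or with $\sigma$. So $\mathcal K$ is closed under $c\mapsto c\pi$ and $c\mapsto c\pi'$.

Let $B$ be the ball of radius $r$ around $v$, and extend each $c$ by $0$ outside $N(v)$. Choose algebraically independent positive numbers $\alpha_j(z)$ and $\beta(\{z,z'\})$, for $0\le j\le\Delta$ and $z,z'\in V(B)$. Put
$$\Theta(c)=\sum_{x:V(B)\to V(B)}\ \prod_{u\in V(B)}\alpha_{c(u)}(x_u)\prod_{uu'\in E(B)}\beta(\{x_u,x_{u'}\}).$$
Since $\mathcal K$ is finite, some $c$ maximizes $\Theta$ over $\mathcal K$ for infinitely many $r$. Fix this $c$.

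Let $\sigma$ be any reflection fixing $v$, with wall $(L,R)$, and let $F$ be its set of fixed vertices in $B$. Let $f_c(x_F)$ be the sum, over the values of $x$ on $L\cap V(B)$, of the product of the factors that involve $L$. Let $m(x_F)>0$ be the product of the factors inside $F$. Then $\Theta(c)=\sum_{x_F}mf_cf_{c\sigma}$. For each of the radii above,
$$0\ge\Theta(c\pi)+\Theta(c\pi')-2\Theta(c)=\sum_{x_F}m\,(f_c-f_{c\sigma})^2.$$
Thus $f_c=f_{c\sigma}$. Evaluate this with $x_F$ the identity. By algebraic independence, the monomial that the identity map contributes to $f_c$ is contributed to $f_{c\sigma}$ by some map $\gamma$. The $\alpha$-variables show that $\gamma$ permutes $L\cap V(B)$ and that $c\gamma=c\sigma$ there. The $\beta$-variables show that $\gamma$, extended by the identity, is an automorphism of $B$.

Letting $r\to\infty$, compactness gives $\gamma\in K_L$ with $c\gamma=c\sigma$ on $L$. For $b\in R$ we get $c(\gamma\sigma\gamma^{-1}b)=c(\gamma\sigma b)=c(b)$. So every wall with $v$ on its boundary has a reflection preserving $c$. By Claim~\ref{claim:wall}, $c$ is constant. This proves necessity.

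\subsection{Proof of Theorem~\ref{thm:main}: sufficiency}\label{sec:suff}

Let $G_n\to H$ with $H$ reflective. Fix an $\epsilon_1$-flat palette and an edge $e_0=(u_0,v_0)$ of $H$. An {\sf invariant coloring} is a random coloring of $H$ whose law is $\Gamma$-invariant.

\step{1} We pass to the limit. For $\Gamma$-invariant functions of edge sets and of vertices, write
$$\Av_Af(A)=\sum_{A\ni e_0}\frac{f(A)}{|A|},\qquad \Av_vf(v)=\frac{f(u_0)}{\deg u_0}+\frac{f(v_0)}{\deg v_0}.$$
By Lemma~\ref{lem:walls}(iv), $\Gamma$ is generated by compact subgroups, so it is unimodular. The mass transport principle~\cite[Section~8.2]{LP} then states that for invariant, absolutely summable $f$,
\begin{equation}\label{eq:mtp}
\Av_A\sum_{v\in V(A)}f(A,v)=\Av_v\sum_{A:\ v\in V(A)}f(A,v).
\end{equation}
For an invariant coloring put $\Phi(\chi)=\Av_A\,\E\,\psi(A,\chi)$.

In proving (\ref{eq:holder}) we may assume that the colored graphs $(G_n,\chi_n)$ converge locally. Identify the limit with $(H,e_0)$ by a Haar-random isomorphism, to get a random coloring $\chi$ of $H$. The same limit arises if we first choose a uniform vertex of $X_n$, or of $Y_n$, and then a uniform edge at it. So $\chi$ is invariant under $\Gamma_{u_0}$ and $\Gamma_{v_0}$, and hence under $\Gamma$. By Lemma~\ref{lem:expansion}, $|E_n|^{-1}\log t_{G_n}(\chi_n)\to\Phi(\chi)$ and $\log\|w\|_{G_n}\to\Phi(w)$. It remains to prove
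\begin{equation}\label{eq:goal}
\Phi(\chi)\le\sum_w\Pr[\chi(e_0)=w]\,\Phi(w).
\end{equation}

\step{2} We define the folding process. For a wall $M=(L,R)$, choose a random reflection with wall $M$ by conjugating any one of them by a Haar-random element of $K_L$. By Lemma~\ref{lem:walls}(iii), this is the unique $K_L$-invariant law on these reflections. So it is $\Gamma$-equivariant. Since $K_R$ commutes with $K_L$, the opposite wall $(R,L)$ gives the same law.

For a finite connected graph $A$, consider the following continuous time Markov chain $\phi_s$ on the homomorphisms from $A$ to $H$, independent of $\chi$. For each wall $M$ whose boundary meets the image of $\phi$, at rate $1$ we replace $\phi$ by $\pi\phi$. Here $\pi$ is the fold of a fresh random reflection with wall $M$. The total rate is bounded by Lemma~\ref{lem:walls}(ii).

If $\partial M$ misses the image of $\phi$, then $\pi\phi$ is $\phi$ or $\sigma\phi$. So, modulo $\Gamma$, the restriction of the chain to a connected subgraph of $A$ is the chain of that subgraph. The law of $\chi\phi$ depends only on $\phi$ modulo $\Gamma$. By Kolmogorov's extension theorem, for each $s$ there is a random coloring $\chi_s$ of $H$ whose restriction to any finite connected $A$ has the law of $\chi\phi_s$, where $\phi_0$ is the inclusion. Factoring an arbitrary $\phi_0$ through its image shows that $\chi_s\phi_0$ always has the law of $\chi\phi_s$. In particular $\chi_s$ is invariant.

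Follow two vertices of $A$ with a common neighbor. By Lemma~\ref{lem:walls}(i), the value of $g$ on their images never decreases. While the images are distinct it increases at rate at least $1$, because $H$ is reflective. It takes finitely many values, so the images eventually coincide. Thus $\phi_s(A)$ is eventually a single edge, almost surely. By dominated convergence, $\Phi(\chi_s)$ tends to the right side of (\ref{eq:goal}) as $s\to\infty$.

For a wall $M$ with random folds $\pi$ and $\pi'$, let
$$\delta_M(A)=\psi(A,\chi_s\pi)+\psi(A,\chi_s\pi')-2\psi(A,\chi_s).$$
The backward equation of the chain, with opposite walls paired, gives
\begin{equation}\label{eq:derivative}
\frac{d}{ds}\Phi(\chi_s)=\frac12\,\Av_A\sum_{M:\ \partial M\cap V(A)\ne\emptyset}\E\,\delta_M(A).
\end{equation}
It suffices to show that this is nonnegative.

\step{3} We write (\ref{eq:derivative}) as a sum of relative entropies. Fix $s$ and write $\chi$ for $\chi_s$. Given $\chi$, let $x$ be a sample from its Gibbs measure. Independently, give the vertices independent uniform labels in $[0,1]$. For $v\in\partial M$, let $U(v)$ be the set of vertices of $\partial M$ with a smaller label than $v$. For $U\subseteq\partial M$, define $\delta^U_M$ like $\delta_M$, with $U$ pinned according to $x$. Since $\delta^U_M(A)$ depends only on $U\cap V(A)$, telescoping gives
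$$\delta_M(A)=\sum_{v\in V(A)\cap\partial M}\left(\delta_M^{U(v)}(A)-\delta_M^{U(v)\cup\{v\}}(A)+\frac{\delta^{\partial M}_M(A)}{|V(A)\cap\partial M|}\right).$$
Take expectations, sum over $M$ and apply (\ref{eq:mtp}). It is then enough to fix $M$ and $v\in\partial M$, and to show that the sum of the bracket over all $A$ containing $v$ has nonnegative expectation.

Consider the last term first. When $\partial M$ is pinned, every density factors over the edges meeting $L$, the edges meeting $R$, and the remaining edges. So $\psi^{\partial M}(A)$ vanishes unless $A$ lies in one of these three classes. In every case we get
$$\delta_M^{\partial M}(A)=\psi^{\partial M}(\sigma A,\chi)-\psi^{\partial M}(A,\chi).$$
Since $\sigma$ fixes $\partial M$ pointwise, the contributions of $A$ and $\sigma A$ cancel.

For the other two terms, write $U=U(v)$. For a coloring $\zeta$ and a state $z$, put
$$P_\zeta(z)=\mu(z)\exp\sum_{A:\ v\in V(A)}\bigl(\psi^{U\cup\{v\}}(A,\zeta)-\psi^U(A,\zeta)\bigr),$$
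where $U$ is pinned according to $x$ and $v$ is pinned to $z$. This is a probability distribution, being a limit of conditional distributions in finite subgraphs. Moreover $P_\chi$ is the conditional law of $x_v$ given $x_U$. For finite $U$ this is the definition of the Gibbs measure, and for infinite $U$ it follows by martingale convergence. The sum in question is
$$\log\frac{P_\chi(x_v)}{P_{\chi\pi}(x_v)}+\log\frac{P_\chi(x_v)}{P_{\chi\pi'}(x_v)}.$$
Given $\chi$, $\sigma$, the labels and $x_U$, its expectation is the sum of two relative entropies, and so is nonnegative. This proves (\ref{eq:goal}) and completes the proof of Theorem~\ref{thm:main}.

\subsection{Proof of Theorem~\ref{thm:lattice}}\label{sec:latticeproof}

Now $H$ is a lattice and the palette is arbitrary. The following standard fact replaces Lemma~\ref{lem:expansion}.

\begin{lemma}\label{lem:local}
Suppose that finite graphs $G_n$, with possibly random colorings $\chi_n$, converge locally to a randomly rooted and colored copy $(H,\chi)$ of $H$. Then $|E_n|^{-1}\E\log t_{G_n}(\chi_n)$ converges. Its limit $\Phi(\chi)$ is a continuous affine function of the limiting law.
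\end{lemma}
\begin{proof}
Give the vertices independent uniform labels, and assign each vertex to the vertex of least label within distance $r$. The ends of an edge get different assignments with probability $|B\triangle B'|/|B\cup B'|$, where $B$ and $B'$ are their balls of radius $r$. Since $H$ has polynomial growth and finitely many orbits, for each $\eta>0$ some $r$ makes this less than $\eta$ for every edge of $H$. Deleting the edges with different assignments changes $|E_n|^{-1}\E\log t_{G_n}(\chi_n)$ by $O(\eta)+o(1)$. The remaining components have bounded size, so the new quantity is the average of a function of a colored ball of bounded radius. All the assertions follow.
\end{proof}

The boxes converge locally to a randomly rooted copy of $H$. So (i) implies (ii) by Theorem~\ref{thm:tensor}, and (ii) implies (iii) by Theorem~\ref{thm:main}. Assume (iii). As in Step~1 of Section~\ref{sec:suff}, it suffices to prove (\ref{eq:goal}) for every invariant coloring, with $\Phi$ as in Lemma~\ref{lem:local}. Then every sequence $G_n\to H$ is H\"older, and hence norming.

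A {\sf cherry} is a path $avb$ with $a\ne b$. A homomorphism $\phi:H\to H$ {\sf narrows} it if $g(\phi a,\phi b)>g(a,b)$. A sequence of finite subgraphs $A_n$ of $H$ is {\sf F\o lner} if only $o(|A_n|)$ of their vertices meet edges outside $A_n$.

\begin{claim}\label{claim:dense}
For every invariant coloring $\chi$ and every $\Gamma$-orbit $O$ of cherries, there are a homomorphism $\phi:H\to H$ and a F\o lner sequence $(A_n)$ such that:
\begin{itemize}
\item[{\bf (i):}] every cherry is either narrowed or mapped into its own orbit;
\item[{\bf (ii):}] the proportion of the cherries of $O$ in $A_n$ that are narrowed is bounded away from zero;
\item[{\bf (iii):}] $\E\log t_{A_n}(\chi\phi)\ge\E\log t_{A_n}(\chi)-o(|A_n|)$.
\end{itemize}
\end{claim}
\begin{proof}
Let $\sigma$ be a reflection, with wall $M=(L,R)$, that separates the ends of a cherry in $O$. Map $H$ to $\mathbb{R}^d$ equivariantly; this map is a quasi-isometry. Let $\Lambda$ be the stabilizer of $M$ in $\Z^d$. By Lemma~\ref{lem:walls}(ii), $\Z^d$ has finitely many orbits on the pairs consisting of a wall and a vertex of its boundary. So $\Lambda$ has finitely many orbits on $\partial M$, and $\partial M$ is at finite Hausdorff distance from the linear span $\Pi$ of $\Lambda$.

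\medskip\noindent{\bf Case 1:} $L$ lies within bounded distance of $\partial M$. Then so does $R$, and $\sigma$ moves vertices a bounded distance. Choose a subgroup $\Lambda'$ such that $\Lambda\oplus\Lambda'$ has finite index in $\Z^d$ and the $\Lambda'$-translates of $L\cup R\cup\partial M$ are disjoint. Let $\tilde\sigma$, $\tilde\pi$ and $\tilde\pi'$ act on each translate by the corresponding conjugate of $\sigma$, $\pi$ and $\pi'$, and fix all other vertices. The graphs $A_n=B_n\cup\tilde\sigma B_n$ form a F\o lner sequence. Conditioning on the states of the fixed vertices and applying the Cauchy--Schwarz inequality gives
$$t_{A_n}(\chi)^2\le t_{A_n}(\chi\tilde\pi)\,t_{A_n}(\chi\tilde\pi').$$
So one of $\tilde\pi,\tilde\pi'$ satisfies (iii) along a subsequence. Both satisfy (i), and both narrow all $(\Lambda\oplus\Lambda')$-translates of our cherry.

\medskip\noindent{\bf Case 2:} $L$, and hence $R$, contains vertices arbitrarily far from $\Pi$. If $\Pi$ had codimension at least two, any two vertices far from $\Pi$ could be joined by a path avoiding $\partial M$. So $\Pi$ is a hyperplane. All far vertices on one side of it lie in $L$, and all those on the other side lie in $R$.

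Translate $M$ far into $R$ to get a wall $(L_1,R_1)$, with reflection $\sigma_1$. Let the slab $\Sigma$ be the graph $H$ with $L\cup R_1$ deleted. Its two ends are the fixed sets of $\sigma$ and $\sigma_1$, and $\Lambda$ acts on it with finitely many orbits. Glue copies of $\Sigma$, indexed by the infinite dihedral group $\langle\sigma,\sigma_1\rangle$, into a two-way infinite chain in which consecutive copies are mirror images along an end. The natural map from this chain to $H$ is bijective on the neighborhood of each vertex, so it is a covering. It has one sheet, because every nontrivial element of the group sends $R\cap L_1$ into $L\cup R_1$. Thus $H$ is this chain. Let $\phi$ map every copy back to $\Sigma$. On each cherry it agrees with an automorphism, or with a fold followed by an automorphism, so (i) holds.

Let $S_n$ be the part of $\Sigma$ within distance $n$ of the origin of $\mathbb{R}^d$. Let $A_n$ be the union of $2k$ consecutive copies of $S_n$, where $k=k(n)\to\infty$ will be chosen below. This is a F\o lner sequence. The $\Lambda$-translates of our cherry and their images along the chain give (ii).

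Let $T_j$ be the transfer operator of the $j$-th copy of $S_n$, colored by $\chi$, where $T_0$ belongs to $S_n$ itself. Its kernel is the density of that copy with both ends pinned, using the square root of the matrix on each edge inside an end. Composing the operators gives
$$\log t_{A_n}(\chi)\le\sum_j\log\|T_j\|+O_n(1),$$
where $\|\cdot\|$ is the $L_2$ operator norm and the error does not depend on $k$ or on the coloring. On the other hand $T_0$ has a strictly positive kernel, so
$$\log t_{A_n}(\chi\phi)=\log\langle1,(T_0T_0^*)^k1\rangle+O_n(1)=2k\log\|T_0\|+O_n(1).$$
By invariance all the $\|T_j\|$ have the same law. So (iii) holds if $k(n)$ grows fast enough.
\end{proof}

Fix an invariant coloring $\chi$. Let $\mathcal I$ be the compact set of laws of the invariant colorings $\zeta$ for which $\zeta(e_0)$ has the law of $\chi(e_0)$ and $\Phi(\zeta)\ge\Phi(\chi)$. List the orbits $O_1,\dots,O_m$ of cherries $avb$ in order of nonincreasing $g(a,b)$. Let $p_i(\zeta)$ be the probability that the two edges of a cherry in $O_i$ get different colors. Choose $\zeta\in\mathcal I$ for which $(p_1,\dots,p_m)$ is lexicographically least.

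Suppose that this vector is nonzero, with first nonzero coordinate $p_i$. Apply Claim~\ref{claim:dense} to $\zeta$ and $O_i$, and let $\zeta'$ be a subsequential local limit of $(A_n,\zeta\phi)$. Since $H$ is edge-transitive, $\zeta'(e_0)$ has the law of $\zeta(e_0)$. So $\zeta'\in\mathcal I$ by (iii) and Lemma~\ref{lem:local}. A narrowed cherry of $O_j$ is mapped to a single edge or into an earlier orbit. Hence $p_j(\zeta')=0$ for $j<i$ by (i), and $p_i(\zeta')<p_i(\zeta)$ by (i) and (ii). This contradicts the choice of $\zeta$.

Therefore $\zeta$ is almost surely monochromatic, and $\Phi(\zeta)$ equals the right side of (\ref{eq:goal}). Since $\Phi(\chi)\le\Phi(\zeta)$, the proof is complete.

\section{Concluding remarks and open questions}\label{sec:open}

\begin{itemize}
\item We have shown that the limit of a locally convergent norming sequence is reflective, and proved the converse for lattices. We have not proved the converse in general. Is every reflective graph the limit of \emph{some} norming sequence? There is evidence for regular trees: Galanis, \v{S}tefankovi\v{c} and Vigoda~\cite{GSV} express the partition function of a symmetric matrix on a random regular bipartite graph through an induced $p\to q$ norm. The hyperbolic tilings are a natural next case.

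\item Is every reflective graph, finite or infinite, of the form $H(W,I,J)$? One difficulty is that a wall can belong to many reflections, as it does in a tree.

\item The constants in Corollary~\ref{cor:stability} come from compactness. It would be interesting to have explicit bounds on $q$ and $\delta$.

\item We have treated only positive matrices. For which lattices does $\limsup|t_{B_n}(w)|^{1/|B_n|}$ define a semi-norm on signed matrices?
\end{itemize}

\end{document}
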